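\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\Le}{\mathcal L}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Ov}{\mathcal O}
\newcommand{\Er}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[BD vector fields with arbitrary divergence]{Vector fields of bounded
deformation with arbitrary divergence: compactness, renormalization and chain rule}
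\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a time-dependent vector field $b$ on $\R^d$ whose symmetric gradient is a
measure, we study families of trajectories with bounded density. Nothing is
assumed about $\dive b$, which may have jump and Cantor parts of either sign.
We prove that two families which are separated at scale $r_0$ remain separated
at scale $r$, up to an error of order $(\log (r_0/r))^{-\alpha}$.

It follows that regular flows are unique and satisfy logarithmic estimates of
continuity and stability. This gives a rate in Bressan's compactness conjecture,
which is new also for $BV$ fields. It also extends the renormalization theorem of
S.~Bianchini and P.~Bonicatto from $BV$ to $BD$.

Finally, we describe $\dive(\beta(u)b)$ for every bounded $BD$ field in every
dimension. For steady nearly incompressible fields it is given by the formula
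which S.~Bianchini and N.~A.~Gusev found in the plane.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Continuity equation and regular flows}
This paper concerns the continuity equation
\begin{equation}\label{CE}
\partial_t\rho+\dive(\rho b)=0
\end{equation}
for a non-smooth vector field $b\colon(0,T)\times\R^d\to\R^d$, $d\ge2$, and the
\emph{integral curves} of $b$, that is, the absolutely continuous solutions of
$\dot\gamma=b(t,\gamma)$.

\begin{definition}
A Borel map $X\colon[0,T]\times\R^d\to\R^d$ is a \emph{regular flow} of $b$ with
\emph{compression constant} $M$ if $X(\cdot,x)$ is an integral curve starting
from $x$ for a.e.\ $x$, and $X(t,\cdot)_\#\Le^d\le M\Le^d$ for all $t$.
\end{definition}

The theory of such flows was developed by DiPerna and Lions \cite{DL} for Sobolev
fields, and by Ambrosio \cite{A} for $BV$ fields with absolutely continuous
divergence. For $W^{1,p}$ fields with $p>1$, Crippa and De Lellis \cite{CDL}
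obtained quantitative estimates in which the divergence plays no role and only
the compression constant appears. Their proof uses the maximal function and
breaks down at $p=1$.

For a smooth field the distance between two trajectories is governed by the
symmetric gradient $Eb=\frac12(Db+Db^T)$. It is therefore natural to consider the
space $BD$ of fields of \emph{bounded deformation}, for which $Eb$ is a measure.
It is strictly larger than $BV$. The uniqueness results known in this class
require the Cantor part of $Eb$ to vanish \cite{ACM,ADM,ABRV}. As recalled in
\cite{ABRV}, the general case has remained open even when $\dive b=0$.

\subsection{Nearly incompressible vector fields and Bressan's conjectures}
In applications to conservation laws $\dive b$ has a singular part. A substitute
for a bound on the divergence is the following notion.

\begin{definition}
A bounded field $b$ is \emph{nearly incompressible} if \eqref{CE} has a solution
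$\rho$ which is bounded above and below by positive constants. It is
\emph{steady nearly incompressible} if, in addition, $b$ and $\rho$ do not depend
on time. It has the \emph{renormalization property} if, whenever $u$ is bounded
and $\rho u$ solves \eqref{CE}, so does $\rho\beta(u)$ for every $\beta\in C^1(\R)$.
\end{definition}

Bressan made two conjectures about smooth fields whose flows have Jacobians
bounded above and below. The \emph{compactness conjecture} \cite{Br1} states that
uniform bounds on $\|b\|_{L^\infty}$ and $\|Db\|_{L^1}$ make the flows precompact
in $L^1_\loc$. Bianchini and Bonicatto \cite{BB} proved it by establishing the
renormalization property for nearly incompressible $BV$ fields. Their proof relies
on Alberti's rank-one theorem and gives no modulus of continuity.

The \emph{mixing conjecture} \cite{Br2} states that mixing a set to scale $\eps$
requires $\|Db\|_{L^1}\ge c|\log\eps|$. It holds for shear flows \cite{Co}, but
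Bou-Rabee and Cooperman \cite{BRC} have recently disproved it in general. The best
general lower bound on the mixing scale that we know of is due to Huysmans and
Said \cite{HS}. It involves a tower of exponentials and requires $\dive b=0$.

\begin{question}\label{q1}
Is the flow controlled quantitatively by its compression constant and the total
mass of $Db$, or even of $Eb$, with no assumption on $\dive b$?
\end{question}

\subsection{The chain rule problem}
Let $b$ and $u$ be a bounded vector field and a bounded function on an open set
$\Omega\subset\R^d$, and suppose that
\begin{equation}\label{lm}
\lambda:=\dive b,\qquad \mu:=\dive(ub)
\end{equation}
are Radon measures. The chain rule problem of Ambrosio, De Lellis and Mal\'y
\cite{ADM} is to express $\dive(\beta(u)b)$ through $\lambda$ and $\mu$. For
$b\in BV$ they solved it up to a term in the Cantor part.

Bianchini and Gusev \cite{BG} showed that this term can be nonzero for a steady
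nearly incompressible field. For such fields in the plane they proved that
\begin{equation}\label{BG}
\dive(\beta(u)b)=f_0(u^+,u^-)\,\lambda+f_1(u^+,u^-)\,\mu
\end{equation}
with bounded functions $u^\pm$ independent of $\beta$. Here $s\mapsto f_0+f_1s$
is the affine function which agrees with $\beta$ at $u^+$ and $u^-$, or the
tangent to $\beta$ at $u^+$ if $u^+=u^-$. For $BV$ fields in any dimension,
\cite{BB} reduces the problem to one-dimensional problems along trajectories.
When $d\ge3$ some regularity of $b$ is necessary \cite{CGSW}.

\begin{question}\label{q2}
Do the renormalization property and formula \eqref{BG} hold for nearly
incompressible $BD$ fields in every dimension?
\end{question}

\subsection{Main results}
We answer both questions affirmatively. All the results follow from one estimate,
which we state first.

\begin{definition}
An \emph{ensemble} is a finite nonnegative measure $\eta$ on absolutely continuous
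curves $\gamma\colon[0,T]\to\R^d$ such that $\iint|\dot\gamma|\,dt\,d\eta<\infty$
and, for every $t$, the image of $\eta$ under $\gamma\mapsto\gamma(t)$ has a
density bounded by $1$. Its \emph{defect} with respect to $b$ is
\[
\Delta(\eta):=\int\!\!\int_0^T|\dot\gamma(t)-b(t,\gamma(t))|\,dt\,d\eta(\gamma).
\]
The \emph{overlap at scale $r$} of two nonnegative integrable functions is
\[
\Ov_r(g,w):=\int_{\R^d}\min(g^r,w^r)\,dx ,
\]
where $g^r(x)$ is the average of $g$ over $B_r(x)$, and $g^0:=g$.
\end{definition}

\begin{theorem}\label{T:main}
There exist $\alpha,C>0$, depending only on $d$, with the following property.
Let $b\in L^1((0,T);BD(\R^d))$ and $K:=\int_0^T|Eb_t|(\R^d)\,dt$. Let $\eta$ and
$\zeta$ be ensembles with densities $g_t$ and $w_t$, and suppose that $g_T$
vanishes outside a ball of radius $N$. Then for $0<r\le r_0\le N$
\begin{equation}\label{main}
\Ov_r(g_T,w_T)\le C\Bigl(\Ov_{r_0}(g_0,w_0)
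+\frac{N^d+K}{\log^\alpha(2r_0/r)}+\frac{\Delta(\eta)+\Delta(\zeta)}{r}\Bigr).
\end{equation}
\end{theorem}

There is no hypothesis on $\dive b$ here, and no lower bound on any density.
The first consequence concerns flows.

\begin{theorem}\label{T:flow}
Let $b\in L^1((0,T);BD_\loc(\R^d))$.
\begin{enumerate}
\item[(i)] Let $\eta$ be a finite measure on integral curves of $b$ whose time
marginals have uniformly bounded densities. Then, for each $t\in[0,T]$, the curve
$\gamma$ is $\eta$-a.e.\ a Borel function of $\gamma(t)$. In particular $b$ has at
most one regular flow. If $b$ is bounded, a nonnegative weakly continuous solution
of \eqref{CE} in $L^\infty((0,T);L^1\cap L^\infty)$ is determined by its value at
any one time.
\item[(ii)] Let $T=1$ and let $X,\tilde X$ be regular flows of $b$ and of a Borel
field $\tilde b$. Suppose that $|b|$, $|\tilde b|$, both compression constants and
$\int_0^1|Eb_t|(B_{M+3})\,dt$ are at most $M$. If
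$|z|+\|b-\tilde b\|_{L^1((0,1)\times B_{M+2})}\le\delta\le\frac14$, then
\[
\sup_{t}\int_{B_1}|X(t,x)-\tilde X(t,x+z)|\,dx\le \frac{C(d,M)}{|\log\delta|^{\alpha}} .
\]
\end{enumerate}
\end{theorem}

With $\tilde b=b$, part (ii) is Bressan's compactness conjecture with an explicit
modulus. It needs only the symmetric gradient and only one of the two bounds on
the Jacobian. We also obtain a lower bound in the mixing problem, in its original
nearly incompressible form.

\begin{corollary}\label{C:mix}
Let $b$ be a smooth field on $[0,1]\times\mathbb T^d$ whose flow $X$ has Jacobian
in $[1/M,M]$, and let $A=\{0<x_d<\frac12\}$. Suppose that $X(1,A)$ and its
complement each fill at least a fraction $1/M$ of every ball of radius
$\eps\le\frac14$. Then $1+\|Eb\|_{L^1}\ge c(d,M)|\log\eps|^\alpha$.
\end{corollary}

By \cite{BRC} none of these estimates can hold with $\alpha=1$. Our exponent is
small, and we do not determine the optimal one.

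The second consequence concerns solutions with measure sources. We write
$\mathcal Dw:=\partial_tw+\dive(wb)$.

\begin{theorem}\label{T:kato}
Let $I$ be an open interval and let $b\in L^1_\loc(I;BD_\loc(\Omega))$ be bounded.
Let $w_1,\dots,w_k$ be bounded nonnegative functions such that each
$\mathcal Dw_i$ is a Radon measure on $I\times\Omega$. If
$H\colon[0,\infty)^k\to\R$ is positively $1$-homogeneous and
$|H(p)-H(q)|\le\sum_iL_i|p_i-q_i|$, then $\mathcal DH(w)$ is a Radon measure and
\[
|\mathcal DH(w_1,\dots,w_k)|\le\sum_iL_i\,|\mathcal Dw_i| .
\]
In particular, if $b$ is nearly incompressible, it has the renormalization property.
\end{theorem}

The third consequence is the chain rule.

\begin{theorem}\label{T:chain}
Let $b\in L^\infty\cap BD_\loc(\Omega)$, let $u$ take values in a compact interval
$J$, and suppose that $\mu$ in \eqref{lm} is a Radon measure. There exist a Borel
partition $\Omega=\Omega_1\cup\Omega_2$, Borel functions
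$u^\pm\colon\Omega_1\to J$ and a Borel family $(\pi_x)_{x\in\Omega_2}$ of
probability measures on $J$ such that for all $\beta\in C^1(\R)$
\[
\dive(\beta(u)b)=\1_{\Omega_1}\bigl(f_0(u^+,u^-)\lambda+f_1(u^+,u^-)\mu\bigr)
+\1_{\Omega_2}\Bigl(\int\beta\,d\pi_x\Bigr)\lambda .
\]
If $b$ is steady nearly incompressible, then one can take $\Omega_2=\emptyset$,
so that \eqref{BG} holds.
\end{theorem}

The second term describes pure sources and sinks. We do not know whether it can
always be absorbed into the first one.

\subsection{Method}
Call the two ensembles black and white. At each of $m$ widely separated scales we
reward a black particle if a ball around it is almost free of white. Before
computing the rewards we may delete any part of the white mass at a fixed price.
For the optimal deletion, the marginal cost of white mass, \emph{summed over all
scales}, is bounded everywhere (Lemma~\ref{L:pot}). This bound replaces the maximal
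function estimate.

It remains to show that $b$ changes each reward by only a small fraction of the
integral of this marginal cost against $|Eb|$. At most scales $b$ is close to a
sum of one-dimensional fields (Section~\ref{S:structure}), so it is enough to
treat a jump across a hyperplane. The difficult case is a compressive jump almost
tangent to the ball. It is harmless if, near the boundary of the ball, distance is
measured by the amount of white mass crossed (Section~\ref{S:plane}).

The telescoping quantity used in Section~\ref{S:structure} appears, for $BV$
fields, in \cite{HS}, and the argument is in the spirit of quantitative
differentiation \cite{CKN}. Lemma~\ref{L:structure} is a quantitative counterpart
of the rigidity results for $BD$ fields with constant polar described in
\cite{DPR}. Measuring distance by mass is related to the use of the stream
function in \cite{BG} and to the cylinders of approximate flow in \cite{BB}.

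\section{Notation}
We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $d$, and
$A\approx B$ if also $B\lesssim A$. Matrices carry the Frobenius norm,
$\|\cdot\|$ is the total mass of a measure, and $B_r=B_r(0)$. A \emph{rigid motion}
is an affine field with skew-symmetric gradient. By $b\in L^1((0,T);BD)$ we mean
that $b$ is integrable and $\int\|Eb_t\|\,dt<\infty$.

We fix a smooth radially nonincreasing probability density $\omega$ supported in
$B_1$, and the probability density $W(x)=c_de^{-|x|}$. We set
$\omega_s=s^{-d}\omega(\cdot/s)$ and $W_s=s^{-d}W(\cdot/s)$.

We use two standard facts about the symmetric gradient. First,
\begin{equation}\label{K1}
\|v-v*\omega_s\|_{L^1}+\|v-v*W_s\|_{L^1}\lesssim s\|Ev\|,\qquad v\in BD(\R^d).
\end{equation}
For averages over balls this follows from the Korn--Poincar\'e inequality
(see \cite{ACD}), since such averages preserve rigid motions. Both kernels are
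mixtures of such averages. Second, Korn's inequality in $L^p$, $p>d$, and Morrey's
inequality give, for $v\in C^1(\overline{B_4})$,
\begin{equation}\label{K2}
\min_{v_0\text{ rigid}}\ \sup_{B_4}|v-v_0|\lesssim\sup_{B_4}|Ev| .
\end{equation}

The overlap is almost monotone:
\begin{equation}\label{mono}
\Ov_r\le2^d\,\Ov_s\qquad\text{for }0\le r\le s .
\end{equation}
Indeed, if $r\ge s/2$ then $g^r\le2^dg^s$. If $r<s/2$ then
$(g^r)^{s/2}\le2^dg^s$, and the average of a minimum is at most the minimum of the
averages.

\section{Structure of BD vector fields at most scales}\label{S:structure}
In this section we show that, if averaging at a large scale hardly decreases
$\|Ev\|$, then on most unit balls $v$ is close to a sum of one-dimensional fields
whose gradients are dominated by $|Ev|$.

\begin{definition}
A \emph{plane wave} is a field $p(x)=\xi\,G(e\cdot x)$ with $\xi,e\in\R^d$,
$|e|=1$ and $G\in C^1(\R)$.
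\end{definition}

\begin{lemma}\label{L:structure}
Let $0<\delta\le\frac12$, $L:=\delta^{-(d+4)^2}$ and $v\in BD(\R^d)$. Put
$S:=Ev*\omega_\delta$, $\mu:=|Ev|*\omega_\delta$ and
\[
\Er(c):=\inf\ \sup_{B_4(c)}\Bigl(\Bigl|S-\sum_iEp_i\Bigr|
+\Bigl(\sum_i|\nabla p_i|-d\cdot\mu\Bigr)_+\Bigr),
\]
where the infimum is over finite families $(p_i)$ of plane waves. Then
\[
\int\Er(c)\,dc\lesssim\delta\|Ev\|+L^3\bigl(\|Ev\|-\|Ev*W_L\|\bigr).
\]
\end{lemma}

\begin{proof}
\emph{Step 1. Reduction to an almost constant polar.}
The function $\Er$ is upper semicontinuous. Fix $z\in\R^d$ and set
\[
M:=(|Ev|*W_L)(z),\quad M':=|Ev*W_L|(z),\quad
[f]:=\int\sup_{B_4(x)}|f|\;W_L(x-z)\,dx .
\]
It suffices to prove that $(\Er*W_L)(z)\lesssim\delta M+L^3(M-M')$, and then to
integrate in $z$.

A translation of $f$ by at most $L$ changes $[f]$ by a bounded factor. Also
$[\nabla^k(\varsigma*\omega_\delta)]\lesssim\delta^{-d-k}(|\varsigma|*W_L)(z)$ for
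every measure $\varsigma$ and $k\le3$. The empty family gives
$(\Er*W_L)(z)\le[S]\lesssim\delta^{-d}M$, which settles the case $M-M'\ge M/L^2$.
We may therefore assume $M=1$ and $1-M'<L^{-2}$.

Let $A:=(Ev*W_L)(z)/M'$. Then
\[
\int\Bigl|\frac{dEv}{d|Ev|}-A\Bigr|^2W_L(x-z)\,d|Ev|(x)=2(1-M')\le2L^{-2}.
\]
Put $Q:=\delta^{-d-3}$ and $s:=\delta^{d+4}$, so that $Qs=\delta$ and
$L=s^{-d-4}$. By the Cauchy--Schwarz inequality
\begin{equation}\label{s1}
[\nabla^k\mu]\lesssim Q,\qquad[\nabla^k(S-A\mu)]\lesssim Q/L\qquad(0\le k\le3).
\end{equation}
Choose orthonormal coordinates in which $A=A_{11}\diag(1,a_2,\dots,a_d)$ with
$1\ge|a_2|\ge\dots\ge|a_d|$. Then $d^{-1/2}\le|A_{11}|\le1$.

\emph{Step 2. Compatibility conditions.}
Since $S$ is a symmetric gradient,
$\partial_j^2S_{ii}+\partial_i^2S_{jj}=2\partial_i\partial_jS_{ij}$. Let
$\mathcal P_j:=\partial_j^2+a_j\partial_1^2$. The pair $(1,j)$ and \eqref{s1} give
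\begin{equation}\label{s2}
[\mathcal P_j\mu]+[\nabla\mathcal P_j\mu]\lesssim Q/L\qquad(j\ge2).
\end{equation}
For $j\ge3$ the pair $(2,j)$ gives
$[a_2\partial_j^2\mu+a_j\partial_2^2\mu]\lesssim Q/L$. Together with \eqref{s2}
this yields
\begin{equation}\label{s3}
a_j^2[\partial_1^2\mu]\le|a_2a_j|\,[\partial_1^2\mu]\lesssim Q/L\qquad(j\ge3).
\end{equation}

Call an index $j\ge2$ \emph{flat} if
$[\partial_j\mu]+|a_j|[\nabla\mu]\lesssim\delta$. Taylor's formula with step
$1/s$ gives $[\partial_i\mu]\lesssim s[\mu]+s^{-1}[\partial_i^2\mu]$ for every $i$.
Hence, by \eqref{s2}, $j$ is flat as soon as
$|a_j|[\partial_1^2\mu]\lesssim Qs^2$. By \eqref{s1} and \eqref{s3} this holds for
all $j\ge3$, and it holds for $j=2$ if $|a_2|\le s^2$.

The index $2$ is also flat if $a_2>0$. Let $\vartheta$ be a smooth radial
probability density on the unit disc of $\R^2$, and let
\[
\mathcal Af(x):=\int f\bigl(x+s^{-1}(\sqrt{a_2}\,y_1e_1+y_2e_2)\bigr)\vartheta(y)\,dy .
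\]
The difference between $\vartheta$ and the Dirac mass at $0$ is the Laplacian of an
integrable function supported in the closed unit disc. Therefore
$[\mathcal Af-f]\lesssim s^{-2}[\mathcal P_2f]$. Integration by parts gives
$[\partial_2\mathcal A\mu]+\sqrt{a_2}\,[\partial_1\mathcal A\mu]\lesssim s[\mu]$.
Taking $f=\nabla\mu$ we obtain
\[
[\partial_2\mu]+\sqrt{a_2}\,[\partial_1\mu]\lesssim Qs+Q/(s^2L)\lesssim\delta .
\]
Since the indices $j\ge3$ are flat, so is $2$.

\emph{Step 3. The case $a_2\ge-s^2$.}
All indices $j\ge2$ are flat. Given $c$, take the $d$ plane waves
$p_j=e_jG_j(x_j)$ with
\[
G_1'(x_1)=A_{11}\mu(x_1,c_2,\dots,c_d),\qquad G_j'=A_{11}a_j\mu(c)\quad(j\ge2).
\]
They show that
\[
\Er(c)\lesssim\sup_{B_4(c)}\Bigl(|S-A\mu|
+\sum_{j\ge2}\bigl(|\partial_j\mu|+|a_j||\nabla\mu|\bigr)\Bigr),
\]
and hence $(\Er*W_L)(z)\lesssim\delta$.

\emph{Step 4. The case $a_2=-\gamma^2$ with $s<\gamma\le1$.}
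Let $n_\pm:=e_1\pm\gamma e_2$. On the plane $c+\operatorname{span}(e_1,e_2)$ use
the coordinates $y_\pm=n_\pm\cdot(x-c)$, in which
$\mathcal P_2=-4\gamma^2\partial_{y_+}\partial_{y_-}$. The set
$\Sigma=\{|y_\pm|\le8\}$ contains the projection of $B_4(c)$ on this plane and lies
within distance $16/s$ of $c$. Let $y^0$ be a minimum point of $\mu$ on $\Sigma$,
and put
\[
g_+(y_+):=\mu(y_+,y_-^0)\ge0,\qquad g_-(y_-):=\mu(y_+^0,y_-)-\mu(y^0)\ge0 .
\]
Then on $\Sigma$
\[
|\mu-g_+-g_-|\lesssim\Theta(c):=s^{-2}\sup_{B_{16/s}(c)}|\mathcal P_2\mu| .
\]
Take the waves $p_\pm=A_{11}n_\mp G_\pm(y_\pm)$ with $G_\pm'=g_\pm$ on $[-8,8]$,
and the waves $p_j$, $j\ge3$, of Step~3. We have
$Ep_\pm=A_{11}\diag(1,a_2,0,\dots,0)\,g_\pm$ and $|\nabla p_\pm|\le2g_\pm$. Thus
\[
\Er(c)\lesssim\Theta(c)+\sup_{B_4(c)}\Bigl(|S-A\mu|
+\sum_{j\ge3}\bigl(|\partial_j\mu|+|a_j||\nabla\mu|\bigr)\Bigr).
\]
Covering $B_{16/s}$ by $O(s^{-d})$ unit balls and using \eqref{s2}, we find
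$(\Theta*W_L)(z)\lesssim s^{-d-2}Q/L\le\delta$. So again
$(\Er*W_L)(z)\lesssim\delta$.
\end{proof}

\section{Distance measured by mass and jumps across hyperplanes}\label{S:plane}
In this section we define the reward of one black particle, placed at the origin,
at unit scale. The main result is Proposition~\ref{P:plane}.

\subsection{The reward}
Let $0<\kappa\le\kappa_0$, where $\kappa_0=\kappa_0(d)$ is small, and put
\[
\eps:=\kappa^{d+4},\quad\sigma:=\eps^6,\quad h:=\eps^8,\quad\tau:=\eps^{10},\quad
\theta:=\eps\,h^{(d+1)/2}.
\]
Note that $\tau+2\sigma^2\le h/16$. For $n\in S^{d-1}$ and $\ell\in\R$ let
\[
\Psi_{n,\ell}(z):=c\,\sigma^{1-d}\tau^{-1}
\chi\Bigl(\frac{|z-(z\cdot n)n|}{\sigma}\Bigr)\chi\Bigl(\frac{z\cdot n-\ell}{\tau}\Bigr).
\]
Here $\chi\ge0$ is a fixed smooth even function, positive exactly on $(-1,1)$, and
$c$ is such that $\int\Psi_{n,\ell}=1$. We call $\supp\Psi_{n,\ell}$ the
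\emph{disc} $(n,\ell)$. We denote by $\nabla^\perp$ the component of the gradient
orthogonal to $n$, and we abbreviate $\int_{S^{d-1}}\int_0^\infty\dots\,d\ell\,dn$
by $\iint$. Using $\Psi_{-n,-\ell}=\Psi_{n,\ell}$ we find
\begin{equation}\label{varpi}
\varpi(z):=\iint\Psi_{n,\ell}(z)\approx(|z|+\sigma)^{1-d},\qquad
\iint|\nabla^\perp\Psi_{n,\ell}(z)|\lesssim\varpi(z)/\sigma .
\end{equation}

Let $0\le w'\le w\le1$. We think of $w$ as the white density and of $w'$ as the
part which has not been deleted. For a function $q$ write
$\bar q(\ell):=\int q\Psi_{n,\ell}$, omitting $n$ from the notation. Let
$\varrho:=\bar w+\kappa\in[\kappa,2]$, and define $Y=Y_n(\ell)$ by
\[
\int_{Y}^{\ell}\varrho(s)\,ds=h .
\]
Then
\begin{equation}\label{Y}
h/2\le\ell-Y\le h/\kappa,\qquad\partial_\ell Y=\varrho(\ell)/\varrho(Y).
\end{equation}
It is essential that $Y$ depends on $w$ and not on $w'$.

Let $k(x):=\min(x_+,\frac12)$. For $R\in[1,2]$ define the \emph{potential} and the
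\emph{penalty}
\[
\varphi(z):=\frac1\theta\iint k(R-Y)\Psi_{n,\ell}(z),\qquad
P(R):=\int\varphi\,w'=\frac1\theta\iint k(R-Y)\,\bar w'(\ell).
\]
The \emph{reward} is
\[
V(w,w'):=\max\Bigl(0,\ \max_{1\le R\le2}\bigl(R-1-P(R)\bigr)\Bigr)\in[0,1].
\]
Below, $k$ and $k'$ are always evaluated at $R-Y$. Note that $\frac12<Y<R$ wherever
$k'\ne0$.

Put $R_1:=R+2h/\kappa<3$. If $z$ lies in the disc $(n,\ell)$ with $\ell\ge0$, then
$\ell\le|z|+\tau$. Moreover $|z|\le\ell+h/16$ when $\ell\ge\frac14$, and
$|z|\le\frac12$ otherwise. Hence \eqref{Y} gives
\begin{equation}\label{kbound}
\tfrac16\bigl(R+\tfrac h4-|z|\bigr)_+\le k(R-Y_n(\ell))\le(R_1-|z|)_+ .
\end{equation}

\begin{lemma}\label{L:opt}
If $V(w,w')>0$ and $R$ attains the maximum, then
\begin{equation}\label{opt}
\iint k'\,\bar w'\le\theta,\qquad\int_{B_R}w'\varpi\le3\theta .
\end{equation}
\end{lemma}

\begin{proof}
We have $R>1$, so the left derivative of $P$ at $R$ is at most $1$. This is the
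first bound. Since $P(R)\le1$, also $\iint\1_{\{R-Y\ge1/2\}}\bar w'\le2\theta$.
Finally, every disc which meets $B_R$ has $Y<R$.
\end{proof}

\subsection{First variation}
Define
\[
f(z):=-\frac1\theta\iint\frac{k'\,\bar w'(\ell)}{\varrho(Y)}
\int_Y^\ell\nabla\Psi_{n,s}(z)\,ds .
\]
The functions $\varphi$ and $f$ vanish outside $\overline{B_{R_1}}$, and
\begin{equation}\label{Gamma}
|\varphi|+|\nabla\varphi|+|f|\le\Gamma:=\kappa^{-A}
\end{equation}
for some $A=A(d)\ge1$. If $w'=0$ on $B_3$, then $f=0$.

\begin{lemma}\label{L:var}
Let $\zeta$ be a finite measure and $a$ a function with values in $[0,1]$. Let
$Z_t$ be maps into $\R^d$ which push $\zeta$ and $a\zeta$ to densities $w_t\le1$
and $w_t'$. If $(Z_t-Z_s)/(t-s)\to\dot Z$ in $L^1(\zeta)$ as $t\to s$, then for
fixed $R$
\[
\frac{d}{dt}\Big|_{t=s}P(R)=\int\bigl(a\nabla\varphi(Z_s)+f(Z_s)\bigr)\cdot\dot Z\,d\zeta .
\]
\end{lemma}

\begin{proof}
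The averages $\bar w=\int\Psi_{n,\ell}(Z_t)\,d\zeta$ and $\bar w'$ are
differentiable at $t=s$, uniformly in $(n,\ell)$. So is $Y$, with
$\varrho(Y)\partial_tY=\int_Y^\ell\partial_t\bar w$. Since $Y$ is strictly
increasing in $\ell$, the function $k$ is differentiable at $R-Y$ for a.e.\
$(n,\ell)$. The formula follows by dominated convergence.
\end{proof}

Accordingly we define the \emph{flux} of a vector field $v$ by
\[
F(v):=\int(w'\nabla\varphi+wf)\cdot v\,dz .
\]
The penalty does not change when $w$ and $w'$ are rotated together. Hence $F$
vanishes on skew-symmetric linear fields.

\subsection{Flux of a planar jump}

\begin{proposition}\label{P:plane}
Suppose that $V(w,w')>0$ and that $R$ attains the maximum. Let
$\Lambda=\{z\cdot e>a\}$ with $a\ge0$, and let $|e|=|\xi|=1$. Then
\begin{equation}\label{plane}
|F(\xi\1_\Lambda)|\lesssim\kappa\int_{\partial\Lambda}(\varphi+\1_{B_4})\,d\Ha^{d-1}.
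\end{equation}
Consequently, every plane wave $p$ satisfies
\begin{equation}\label{wave}
|F(p-p(0))|\lesssim\kappa\int(\varphi+\1_{B_4})|\nabla p|\,dz .
\end{equation}
\end{proposition}

\begin{proof}
The flux vanishes if $a\ge R_1$. So let $D:=R_1-a>0$, and put
$I:=\int_{\partial\Lambda}\varphi\,d\Ha^{d-1}$ and $v:=\xi\1_\Lambda$. We must show
that $|F(v)|\lesssim\kappa(1+I)$.

\emph{Step 1. Decomposition of the flux.}
For a function $q$ put
\[
J_q(\ell):=\int q\,(v\cdot n)\Psi_{n,\ell},\qquad
S_q(\ell):=\int q\,v\cdot\nabla^\perp\Psi_{n,\ell},
\]
so that $\int q\,v\cdot\nabla\Psi_{n,\ell}=S_q-\partial_\ell J_q$. For $q=1$ this
expression equals $-\overline{\dive v}$, where
$\overline{\dive v}(\ell):=\int\Psi_{n,\ell}\,d(\dive v)$. Writing
$J:=J_{w+\kappa}$ and $S:=S_{w+\kappa}$, we get
\[
\int w\,v\cdot\nabla\Psi_{n,\ell}=S-\partial_\ell J+\kappa\,\overline{\dive v} .
\]
We insert this in the definition of $F$. In the part of $F$ containing
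$\nabla\varphi$ we integrate $-k\,\partial_\ell J_{w'}$ by parts, using \eqref{Y}.
The boundary term $\frac12J_{w'}(0)$ is odd in $n$ and has zero integral. The
result is $F(v)=T_1-T_2-T_3-T_4-T_5$, where
\begin{align*}
T_1&=\frac1\theta\iint k\,S_{w'}(\ell),&
T_2&=\frac1\theta\iint\frac{k'}{\varrho(Y)}
 \bigl(\varrho(\ell)J_{w'}(\ell)-\bar w'(\ell)J(\ell)\bigr),\\
T_3&=\frac1\theta\iint\frac{k'\bar w'(\ell)}{\varrho(Y)}\,J(Y),&
T_4&=\frac1\theta\iint\frac{k'\bar w'(\ell)}{\varrho(Y)}\int_Y^\ell S\,ds,\\
T_5&=\frac\kappa\theta\iint\frac{k'\bar w'(\ell)}{\varrho(Y)}
 \int_Y^\ell\overline{\dive v}\,ds .
\end{align*}

\emph{Step 2. The divergence term.}
Since $\bar w'\le\varrho$, \eqref{Y} gives
$k'\bar w'(\ell)/\varrho(Y)\le-\partial_\ell[k(R-Y)]$. We enlarge the interval
$(Y,\ell)$ to $(0,\ell)$ and apply Fubini's theorem. As
$|\dive v|\le\Ha^{d-1}|_{\partial\Lambda}$, we obtain
\[
|T_5|\le\frac\kappa\theta\iint k\int\Psi_{n,\ell}\,d|\dive v|\le\kappa I .
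\]

\emph{Step 3. Bounds valid for every hyperplane.}
We have $|J_{w'}|\le\bar w'$, $|J|\le\varrho$ and $|S|\lesssim1/\sigma$. By
\eqref{Y} and \eqref{opt},
\begin{equation}\label{crude}
|T_2|+|T_3|\lesssim\kappa^{-1},\qquad
|T_4|\lesssim\frac{h}{\sigma\kappa^2}\le\kappa .
\end{equation}
By \eqref{varpi} and \eqref{kbound},
\[
|T_1|\lesssim\frac1{\sigma\theta}\int_\Lambda w'\varpi\,(R_1-|z|)_+\,dz .
\]
On $\Lambda\cap B_R$ we use $R_1-|z|\le D$ and \eqref{opt}. The set
$\Lambda\cap B_{R_1}\setminus B_R$ has volume $\lesssim(h/\kappa)D^{(d-1)/2}$, and
on it $R_1-|z|\le2h/\kappa$ and $\varpi\lesssim1$. Therefore
\begin{equation}\label{T1}
|T_1|\lesssim\frac D\sigma+\frac{h^2D^{(d-1)/2}}{\kappa^2\sigma\theta}
\lesssim\frac{\eps}{\kappa^2}\Bigl(1+(D/h)^{(d+1)/2}\Bigr).
\end{equation}

\emph{Step 4. The case $a\le R+h/8$.}
Here the hyperplane meets the region where $\varphi$ is large. Let
$D':=R+h/4-a$. Then $D'\ge h/8$ and $D\lesssim D'/\kappa$. By \eqref{varpi} and
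\eqref{kbound}, $\varphi\gtrsim D'/\theta$ on a $(d-1)$-dimensional ball of radius
$\approx\sqrt{D'}$ in $\partial\Lambda$. Hence
\[
I\gtrsim\eps^{-1}(D'/h)^{(d+1)/2}.
\]
Thus $1\lesssim\eps I$ and $(D/h)^{(d+1)/2}\lesssim\kappa^{-(d+1)/2}\eps I$. Now
\eqref{crude} and \eqref{T1} give $|T_1|+|T_2|+|T_3|\lesssim\kappa I$.

\emph{Step 5. The case $a>R+h/8$.}
Now $D\le2h/\kappa$, so $|T_1|\lesssim\eps\kappa^{-(d+5)/2}\le\kappa$. If $k'\ne0$,
the disc $(n,Y)$ lies in $B_{R+h/16}$ and does not meet $\Lambda$. Hence $T_3=0$.

The integrand of $T_2$ is $\lesssim1/\kappa$, and it vanishes if $v$ is constant on
the disc $(n,\ell)$. Suppose that $k'\ne0$ and that this disc contains a point
$z\in\partial\Lambda$. Then $z\cdot e=R_1-D$ and $|z|\le R_1$, whence
$|n-e|\lesssim\sqrt D+\sigma\lesssim\sqrt{h/\kappa}$. Decomposing $z$ along $n$ and
$n^\perp$, we find
\[
|\ell\,(n\cdot e)-a|\le\tau+\sigma|n-e|\lesssim\sigma\sqrt{h/\kappa}.
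\]
Such pairs $(n,\ell)$ form a set of measure $\lesssim\sigma(h/\kappa)^{d/2}$, so
\[
|T_2|\lesssim\frac{\sigma(h/\kappa)^{d/2}}{\kappa\theta}
=\eps\,\kappa^{-1-d/2}\le\kappa .
\]
This proves \eqref{plane}.

To obtain \eqref{wave} we integrate \eqref{plane} using the identity
\[
G(e\cdot z)-G(0)=\int_0^\infty
\bigl(G'(a)\1_{\{e\cdot z>a\}}-G'(-a)\1_{\{-e\cdot z>a\}}\bigr)\,da .\qedhere
\]
\end{proof}

\section{The overlap estimate}\label{S:main}
In this section we combine many scales and prove Theorem~\ref{T:main}. With
$\kappa$ and $\Gamma$ as in Section~\ref{S:plane}, let
\begin{equation}\label{param}
\delta:=\kappa/\Gamma,\quad L:=\delta^{-(d+4)^2},\quad
m:=\lceil\Gamma L^3/\kappa\rceil,\quad r_j:=r_0(\delta/L)^j\quad(1\le j\le m).
\end{equation}

\subsection{The functional}
For integrable $g,w$ with values in $[0,1]$ put
$V_j(c):=V\bigl(w(c+r_j\cdot),w'(c+r_j\cdot)\bigr)$ and
\[
U(g,w):=\max_{0\le w'\le w}\Bigl\{\frac1m\sum_{j=1}^m\int g(c)V_j(c)\,dc
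-\int(w-w')\,dx\Bigr\}.
\]
The reward $V_j(c)$ is continuous in $c$ and weakly continuous in $w'$, and the
admissible $w'$ form a weakly compact subset of $L^1$. So the maximum is attained.

Fix a maximizer $w'$. Let $A_j:=\{V_j>0\}$. For $c\in A_j$ let $R_j(c)$ be the
largest optimal $R$; it is a Borel function of $c$. With $\varphi$ and $F$ the
corresponding potential and flux, put
\[
\varphi_{j,c}(x):=r_j^{-d}\varphi\Bigl(\frac{x-c}{r_j}\Bigr),\qquad
F_{j,c}(v):=F\Bigl(\frac{v(c+r_j\cdot)-v(c)}{r_j}\Bigr).
\]
Finally, let
\[
A_j':=\{c\in A_j:\dist(c,\supp w')\le3r_j\},\qquad
\Phi_j:=\int_{A_j'}g(c)\,\varphi_{j,c}\,dc .
\]
By \eqref{Gamma}, $|\nabla\Phi_j|\lesssim\Gamma/r_j$.

\begin{lemma}\label{L:ends}
We have $\int g-U(g,w)\lesssim\Ov_{r_0}(g,w)$. If $g$ vanishes outside a ball of
radius $N\ge r_0$ and $r\le r_m/2$, then
$\Ov_r(g,w)\lesssim\int g-U(g,w)+\theta N^d$.
\end{lemma}

\begin{proof}
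Tile $\R^d$ by cubes $Q$ of side $3r_1$, and let $3Q$ be the concentric cube of
triple side. Whenever $\int_{3Q}w\le\int_Qg$, delete all of $w$ in $3Q$. For this
competitor all rewards equal $1$ on such a cube $Q$. Hence, by \eqref{mono},
\[
\int g-U\le\sum_Q\min\Bigl(\int_Qg,\int_{3Q}w\Bigr)
\lesssim\Ov_{6\sqrt d\,r_1}\lesssim\Ov_{r_0}.
\]

For the second claim fix $j$ and let $s=r_j/2$. We have
\[
\min(g^s,w^s)\le(g\1_{\R^d\setminus A_j})^s+(w-w')^s
+\min\bigl((g\1_{A_j})^s,(w')^s\bigr).
\]
If the last term is nonzero at $x$, then $x$ lies in a fixed ball of radius $2N$
and $B_s(x)\subset B_{r_j}(c)$ for some $c\in A_j$. By \eqref{opt} this term is then
$\lesssim\theta$. Therefore
\[
\Ov_r\lesssim\Ov_s\lesssim\int g(1-V_j)+\int(w-w')+\theta N^d ,
\]
and it remains to average over $j$.
\end{proof}

A single $\Phi_j$ can be as large as a negative power of $\kappa$. Nevertheless,
optimality of $w'$ bounds their average.

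\begin{lemma}\label{L:pot}
$\frac1m\sum_j\Phi_j\lesssim1$ everywhere on $\R^d$.
\end{lemma}

\begin{proof}
Let $G$ be the open set where $\frac1m\sum_j\Phi_j>1$. Replace $w'$ by
$w'\1_{\R^d\setminus G}$. No reward decreases. For $c\in A_j'$ we may keep the
radius $R_j(c)$ and hence the potential, so $V_j(c)$ increases by at least
$\int_G\varphi_{j,c}w'$. The expression to be maximized thus increases by at least
$\int_G(\frac1m\sum_j\Phi_j-1)w'$. It follows that $w'=0$ a.e.\ in $G$, that is,
$\sum_j\Phi_j\le m$ on $\supp w'$.

If $\supp w'$ is empty, all $\Phi_j$ vanish. Otherwise let $x\in\R^d$, and let $y$
be a nearest point of $\supp w'$. Then $\Phi_j(x)=0$ unless $|x-y|\le6r_j$. Hence
\[
\sum_j\Phi_j(x)\le\sum_j\Phi_j(y)+C\Gamma\sum_{j:\ 6r_j\ge|x-y|}\frac{|x-y|}{r_j}
\lesssim m+\Gamma\lesssim m .\qedhere
\]
\end{proof}

\subsection{The total flux}

\begin{proposition}\label{P:flux}
For every $v\in BD(\R^d)$
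\[
\frac1m\sum_{j=1}^m\int_{A_j'}g(c)\,|F_{j,c}(v)|\,dc\lesssim\kappa\|Ev\| .
\]
\end{proposition}

\begin{proof}
Define $v_m:=v$ and $v_{j-1}:=v_j*W_{Lr_j}$. Put
\[
\hat v_j:=v_j*\omega_{\delta r_j}=v*\vartheta_j,\qquad
\mu_j:=|Ev_j|*\omega_{\delta r_j}\le|Ev|*\vartheta_j,
\]
where $\vartheta_j:=\omega_{\delta r_j}*W_{Lr_{j+1}}*\dots*W_{Lr_m}$. Since
$Lr_{j+1}=\delta r_j$, the probability density $\vartheta_j$ has first moment
$\lesssim\delta r_j$, and $\|v-\hat v_j\|_{L^1}\lesssim\delta r_j\|Ev\|$ by
\eqref{K1}. By \eqref{Gamma},
\[
\int_{A_j'}g\,|F_{j,c}(v-\hat v_j)|\,dc
\lesssim\frac\Gamma{r_j}\|v-\hat v_j\|_{L^1}\lesssim\kappa\|Ev\| .
\]

Let $\Er_j$ be the error function of Lemma~\ref{L:structure} for $v_j$, with $r_j$
as the unit of length. The differences of masses telescope, so
\begin{equation}\label{tele}
\sum_j\int\Er_j\lesssim m\delta\|Ev\|+L^3\sum_j\bigl(\|Ev_j\|-\|Ev_{j-1}\|\bigr)
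\le(m\delta+L^3)\|Ev\| .
\end{equation}
On $B_{4r_j}(c)$ we use \eqref{K2} to write $\hat v_j$ as the sum of an almost
optimal family of plane waves, a rigid motion and a remainder. The rigid motion has
zero flux. We apply \eqref{wave} to the waves and \eqref{Gamma} to the errors, and
obtain
\[
|F_{j,c}(\hat v_j)|\lesssim
\kappa\int\bigl(\varphi_{j,c}+r_j^{-d}\1_{B_{4r_j}(c)}\bigr)\mu_j\,dx+\Gamma\,\Er_j(c).
\]
After integration against $g$ over $A_j'$, the first term is
$\lesssim\kappa\int(\Phi_j+1)\mu_j\,dx$. The Lipschitz bound on $\Phi_j$ gives
\[
\int(\Phi_j+1)\mu_j\,dx\le\int\Phi_j\,d|Ev|+(1+C\Gamma\delta)\|Ev\| .
\]
By Lemma~\ref{L:pot} the average of the right-hand side over $j$ is
$\lesssim\|Ev\|$. By \eqref{tele} and \eqref{param},
$\frac\Gamma m\sum_j\int\Er_j\lesssim\kappa\|Ev\|$. The claim follows.
\end{proof}

\subsection{Evolution of the functional}

\begin{proof}[Proof of Theorem~\ref{T:main}]
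Let $U(t):=U(g_t,w_t)$.

\emph{Step 1. Transport of a maximizer.}
Fix $s$, and let $w'$, $A_j$, $R_j$ be optimal at time $s$. Put
$a(\gamma):=(w'/w_s)(\gamma(s))$, and let $w'_t\le w_t$ be the density of $a\zeta$
at time $t$. Let $P_j(t,c,R)$ be the penalty of the pair
$(w_t(c+r_j\cdot),w'_t(c+r_j\cdot))$. Define
\[
U_s(t):=\frac1m\sum_j\int_{\{\gamma(s)\in A_j\}}
\Bigl(R_j(\gamma(s))-1-P_j\bigl(t,\gamma(t),R_j(\gamma(s))\bigr)\Bigr)d\eta
-\int(1-a)\,d\zeta .
\]
Then $U(t)\ge U_s(t)$ for all $t$, with equality at $t=s$.

The averages $\bar w,\bar w'$ depend in a Lipschitz way on the centre and on the
white positions, the latter measured in $L^1(\zeta)$. Since $\varrho\ge\kappa$, so
do $Y$ and the penalty. Hence
\[
|U_s(t)-U_s(s)|\le C'\int|\gamma(t)-\gamma(s)|\,d(\eta+\zeta)
\]
with $C'$ independent of $s$ and $t$. Exchanging $s$ and $t$, we see that $U$ is
absolutely continuous.

\emph{Step 2. The derivative.}
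For a.e.\ $s$ the function $U$ is differentiable at $s$, $b_s\in BD$, and
$(\gamma(t)-\gamma(s))/(t-s)\to\dot\gamma(s)$ both $(\eta+\zeta)$-a.e.\ and in
$L^1(\eta+\zeta)$. Fix such an $s$. For $\eta$-a.e.\ $\gamma$ with
$c:=\gamma(s)\in A_j$ we apply Lemma~\ref{L:var} to the measure $r_j^{-d}\zeta$ and
the maps $Z_t(\tilde\gamma)=(\tilde\gamma(t)-\gamma(t))/r_j$. The derivative of the
penalty is zero if $c\notin A_j'$. Otherwise it equals $F_{j,c}(b_s)$ up to an
error
\[
\lesssim\frac\Gamma{r_j}\Bigl(\mathrm{err}(\gamma)
+r_j^{-d}\int_{\{|\tilde\gamma(s)-c|\le3r_j\}}\mathrm{err}(\tilde\gamma)\,d\zeta\Bigr),
\qquad\mathrm{err}(\gamma):=|\dot\gamma(s)-b(s,\gamma(s))| .
\]
The Lipschitz bound of Step~1 allows differentiation under the integral in
$\eta$. Since $U-U_s$ has a minimum at $s$, we have $U'(s)=U_s'(s)$. We now use
$g_s\le1$, the bound $\frac1m\sum_j\Gamma/r_j\le1/r_m$ and
Proposition~\ref{P:flux}:
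\[
-U'(s)\lesssim\kappa\|Eb_s\|+\frac1{r_m}\int\mathrm{err}\,d(\eta+\zeta).
\]

\emph{Step 3. Choice of $\kappa$.}
We integrate in $s$ and apply Lemma~\ref{L:ends} at times $0$ and $T$. Since
$\int g_t$ is constant and $\theta\le\kappa$, for $r\le r_m/2$ we obtain
\[
\Ov_r(g_T,w_T)\lesssim\Ov_{r_0}(g_0,w_0)+\kappa(N^d+K)
+\frac{\Delta(\eta)+\Delta(\zeta)}{r}.
\]
By \eqref{param} there is $\alpha=\alpha(d)>0$ such that
$\log(4r_0/r_m)\le\kappa^{-1/\alpha}$ for all $\kappa\le\kappa_0$. Take
$\kappa=\log^{-\alpha}(2r_0/r)$. If $\kappa\le\kappa_0$, then $r\le r_m/2$ and
\eqref{main} follows. If $\kappa>\kappa_0$, then \eqref{main} follows from
$\Ov_r\le\int g_T\lesssim N^d$.
\end{proof}

\section{Uniqueness and compactness of flows}
Theorem~\ref{T:main} applies on any time interval. It also applies backward in
time, on replacing $b(t,x)$ by $-b(-t,x)$.

\begin{proof}[Proof of Theorem~\ref{T:flow}]
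(i) We may assume that the densities are at most $1$. Fix $s,t\in[0,T]$ and a Borel
set $A$. Split $\eta$ into its restrictions to $\{\gamma(s)\in A\}$ and to the
complement. We claim that the two parts have mutually singular marginals at time
$t$.

By monotone convergence it is enough to consider curves contained in a fixed ball.
We may then cut $b$ off outside a larger ball, and both parts are ensembles with
zero defect. Their overlap $\Ov_{r_0}$ at time $s$ tends to $\Ov_0=0$ as $r_0\to0$.
Let $r\to0$ and then $r_0\to0$ in \eqref{main}. We obtain $\Ov_0=0$ at time $t$,
which is the claim.

Thus $\{\gamma(s)\in A\}$ coincides, up to an $\eta$-null set, with a set of the
form $\{\gamma(t)\in A'\}$. Countably many sets $\{\gamma(s)\in A\}$ generate the
Borel $\sigma$-algebra of the space of curves. Hence $\gamma$ is a.e.\ a Borel
function of $\gamma(t)$.

For two regular flows, apply this with $t=0$ to the sum of the two measures on
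curves induced by Lebesgue measure on a ball. For two nonnegative solutions, apply
it to the sum of the measures on integral curves which represent them by the
superposition principle (see \cite[Section~2]{ABRV}).

(ii) Constants may depend on $M$. All trajectories involved stay in $B_{M+2}$, so
we may cut $b$ off within $B_{M+3}$ and assume $K\lesssim1$. Fix $t$ and a
half-space $\Lambda$, and let
\[
G:=\{x\in B_1:X(t,x)\in\Lambda,\ \tilde X(t,x+z)\notin\Lambda\}.
\]
Let $\eta$ and $\zeta$ be the images of $M^{-1}\Le^d|_G$ under
$x\mapsto X(\cdot,x)$ and $x\mapsto\tilde X(\cdot,x+z)$. Then $\Delta(\eta)=0$ and
$\Delta(\zeta)\le\delta$.

At time $t$ their densities lie on opposite sides of $\partial\Lambda$, so
$\Ov_{r_0}\lesssim r_0$. At time $0$ their densities are $\1_G/M$ and
$\1_{G+z}/M$, so $\Ov_r\gtrsim|G|$ for $r\ge2|z|$. We apply \eqref{main} backward
from $t$ to $0$, with $N=1$, $r=\delta^{1/2}$ and $r_0=\delta^{1/4}$. This gives
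$|G|\lesssim|\log\delta|^{-\alpha}$. It remains to take $\Lambda=\{\pm y_i>a\}$,
to integrate over $|a|\le M+2$, and to sum over $i$ and the two signs.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:mix}]
Constants may depend on $M$. Lift $b$ and $A$ to $\R^d$, and take $N$ much larger
than $1+\|b\|_\infty$. Let $\eta$ and $\zeta$ consist of the trajectories which end
in $B_N$ and start in $A$ and in its complement respectively, with initial density
$1/M$. After a cutoff between $B_{2N}$ and $B_{3N}$ we have
$K\lesssim N^d(1+\|Eb\|_{L^1})$. At time $1$ we have $\Ov_\eps\gtrsim N^d$, and at
time $0$ we have $\Ov_{r_0}\lesssim r_0N^d$. For a small constant $r_0$,
\eqref{main} gives the claim when $\eps\le r_0^2$. For larger $\eps$ the claim is
trivial.
\end{proof}

\section{Renormalization}
In this section we pass from trajectories to solutions with sources. We use
Smirnov's decomposition \cite{Sm} in the following form (see \cite{BB}).

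\begin{theorem}\label{T:smirnov}
Let $b$ be a bounded Borel field. Let $w\ge0$ be bounded and compactly supported in
$\R\times\R^d$, and suppose that $\mathcal Dw$ is a measure. Then there is a finite
measure $\eta$ on integral curves $\gamma\colon[t^-_\gamma,t^+_\gamma]\to\R^d$ of
$b$ such that for every bounded Borel function $\psi$
\[
\int\psi w\,dt\,dx=\int\!\!\int_{t_\gamma^-}^{t_\gamma^+}\psi(t,\gamma(t))\,dt\,d\eta,
\qquad
\int\psi\,d|\mathcal Dw|=\int\sum_\pm\psi\bigl(t^\pm_\gamma,\gamma(t_\gamma^\pm)\bigr)\,d\eta .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:kato}]
The statement is local. Multiplying $w$ by a cutoff, and $b$ by another one equal
to $1$ near the support of the first, we may work in $\R\times\R^d$ with compact
supports. Let $\eta_i$ represent $w_i$ as in Theorem~\ref{T:smirnov}.

\emph{Step 1.}
Fix $s>0$ and let $I_l:=[ls,(l+1)s]$, $l\in\mathbb Z$. Let $\eta_i^l$ be the
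restriction of $\eta_i$ to the curves defined on all of $I_l$, regarded as a
measure on curves on $I_l$. Its marginals have densities $w_i^l(t)$, which satisfy
$w_i^l(t)\le w_i(t)$ for a.e.\ $t\in I_l$. By weak continuity they are bounded for
all $t\in I_l$.

Write $\eta_i^l=p_i\eta^l$, where $\eta^l:=\sum_i\eta_i^l$. By
Theorem~\ref{T:flow}(i), for each $t\in I_l$ the vector $p=(p_1,\dots,p_k)$ is a
function of $\gamma(t)$. By homogeneity, $H(w^l(t))$ is then the density at time
$t$ of the signed measure $H(p)\eta^l$. Hence $H(w^l)$ is a weakly continuous
solution of \eqref{CE} on $I_l$.

\emph{Step 2.}
Let $w^{(s)}$ equal $w^l$ in the interior of $I_l$. Then
$\|w_i-w_i^{(s)}\|_{L^1}\le2s\|\eta_i\|$. By Step~1, for every test function $\psi$
\[
|\langle\mathcal DH(w^{(s)}),\psi\rangle|
\le\sum_iL_i\sum_l\int|\psi(ls,x)|\,|w_i^l(ls,x)-w_i^{l-1}(ls,x)|\,dx .
\]
The last difference is due to the curves which are defined on exactly one of
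$I_{l-1}$ and $I_l$. The graph of such a curve has an endpoint within distance
$O(s)$ of $(ls,\gamma(ls))$, and each endpoint arises for at most one $l$. The
right-hand side is therefore at most
$\sum_iL_i\int|\psi|\,d|\mathcal Dw_i|+O(s)$. Letting $s\to0$ proves the
inequality.

\emph{Step 3.}
For the renormalization property we may assume that $u\ge0$ and that $\beta$ has
compact support. We take $w=(\rho,\rho u)$ and the Lipschitz function
$H(w_1,w_2)=w_1\beta(w_2/w_1)$, extended by $0$ where $w_1=0$.
\end{proof}

\section{Chain rule}
In this section we show that the inequality of Theorem~\ref{T:kato} already forces
the form of the chain rule. The reason is the classical description of
subalgebras of codimension one, whose proof we include.

\begin{lemma}\label{L:alg}
Let $Q\subset\R^k$ be a compact box with nonempty interior. Let $S$ be a continuous
linear functional on $C^1(Q)$ with $S(1)=0$, whose kernel is closed under
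multiplication. Then either $S(f)=c\,(f(y)-f(z))$ or $S(f)=\xi\cdot\nabla f(y)$,
for some $y,z\in Q$, $c\in\R$ and $\xi\in\R^k$.
\end{lemma}

\begin{proof}
Regard $S$ as a distribution of order at most one on $\R^k$. Suppose that its
support contains three points. Choose $f_1,f_2,f_3$ supported in disjoint
neighbourhoods of these points, with $S(f_i)=1$. Choose $\chi$ supported in the
first neighbourhood, with $\chi f_1=f_1$. Then $f_1-f_2$ and $\chi-S(\chi)f_3$ lie
in the kernel, but their product $f_1$ does not. So the support has at most two
points. If it has at most one, $S$ has the second form.

Suppose that the support is $\{y,z\}$ with $y\ne z$. Choose $f_2$ supported near
$z$ with $S(f_2)=1$. For $f,g$ supported near $y$, the product of $f-S(f)f_2$ and
$g-S(g)f_2$ lies in the kernel. Hence
\[
S(fg)=-S(f_2^2)\,S(f)S(g).
\]
Here $S(f_2^2)\ne0$, because $y$ is in the support. If $f(y)=0$, then $f^2$ and its
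gradient vanish at $y$, so $S(f^2)=0$ and therefore $S(f)=0$. Thus near $y$ the
functional $S$ is a multiple of the Dirac mass. The same holds near $z$, and
$S(1)=0$ gives the first form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:chain}]
We may assume that $J$ is not a point. In general let $v:=u$ and $Q:=J$. If $b$ is
steady nearly incompressible with density $\rho\in[C_1,C_2]$, where $0<C_1<C_2$, let
instead $v:=(u,\rho)$ and $Q:=J\times[C_1,C_2]$. Put $\nu:=|\lambda|+|\mu|$. We
apply Theorem~\ref{T:kato} to functions independent of time.

\emph{Step 1. The pointwise functional.}
Let $y_0$ be the lowest corner of $Q$. Extend $f\in C^1(Q)$ to a $C^1$ function of
comparable norm, supported in a fixed compact set. Take $w=(1,v-y_0)$ and
$H(p_0,p)=p_0f(y_0+p/p_0)$. We obtain
\[
|\dive(f(v)b)|\le C\|f\|_{C^1(Q)}\,\nu .
\]
Polynomials with rational coefficients are dense in $C^1(Q)$. Hence there is a
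Borel family of uniformly bounded linear functionals $T_x$ on $C^1(Q)$ such that
\[
\dive(f(v)b)=T_x(f)\,\nu\qquad\text{for all }f\in C^1(Q).
\]

Next let $N\in\mathbb N$ and let $p,q\in C^1(Q)$ satisfy $0<q<Np$. Take
$w=(p(v),q(v))$ and $H(w_1,w_2)=w_1\min(w_2/w_1,N)^2$. We obtain
\begin{equation}\label{quad}
|T_x(q^2/p)|\le C_N\bigl(|T_x(p)|+|T_x(q)|\bigr)
\end{equation}
for $\nu$-a.e.\ $x$. By density, outside one $\nu$-null set \eqref{quad} holds for
all $N$, $p$ and $q$ simultaneously. Fix $x$ outside this set.

\emph{Step 2. The first alternative.}
Suppose that $T_x(p)=0$ for some strictly positive $p\in C^1(Q)$. Let
$S(f):=T_x(pf)$, so that $S(1)=0$. If $f>0$ and $S(f)=0$, then \eqref{quad} with
$q=pf$ gives $S(f^2)=0$. Adding constants removes the assumption $f>0$. By
polarization the kernel of $S$ is closed under multiplication.

We apply Lemma~\ref{L:alg}. Let $u^+$ and $u^-$ be the first coordinates of $y$ and
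$z$, with $z=y$ in the second case. We regard functions of $s\in J$ as functions of
the first coordinate on $Q$. The function $\beta(s)-f_0-f_1s$ vanishes at $u^\pm$,
and so does its derivative if $u^+=u^-$. It is therefore annihilated by
$T_x=S(\cdot/p)$. Thus for all $\beta$
\begin{equation}\label{alt1}
T_x(\beta)=f_0(u^+,u^-)\,T_x(1)+f_1(u^+,u^-)\,T_x(s).
\end{equation}
Here $T_x(1)\nu=\lambda$ and $T_x(s)\nu=\mu$. In the nearly incompressible case this
alternative occurs for $\nu$-a.e.\ $x$, with $p(y_1,y_2)=y_2$, because
$\dive(\rho b)=0$.

\emph{Step 3. The second alternative.}
Otherwise $T_x$ has constant sign on the convex set of strictly positive functions.
Then $T_x/T_x(1)$ is integration against a probability measure $\pi_x$, which gives
the second term of the formula.

It remains to make the choices measurable. The triples $(x,u^+,u^-)$ satisfying
\eqref{alt1} for all monomials $\beta$, and hence for all $\beta\in C^1$, form a
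Borel set with compact sections. Its projection $\Omega_1$ is Borel and admits a
Borel selection $u^\pm$ \cite[Theorem~18.18]{Ke}. We add the exceptional
$\nu$-null set to $\Omega_1$, with constant $u^\pm$ there, and put
$\Omega_2:=\Omega\setminus\Omega_1$.
\end{proof}

\end{document}
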